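\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{step}{Step}
\newtheorem{case}{Case}
\theoremstyle{remark}
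\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Uniformization for singular K\"ahler metrics]{A uniformization theorem\\ for singular K\"ahler metrics\\ of semipositive bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove the generalized Frankel conjecture for singular K\"ahler metrics. Let $X$ be a compact K\"ahler manifold whose tangent bundle has a positively curved singular Hermitian metric, and suppose that the fundamental form of this metric is a closed current. Then the universal cover of $X$ is the product of a complex Euclidean space and a Hermitian symmetric space of compact type. The metric may be unbounded on every open set, and nothing is assumed about its potentials. For smooth metrics, this is the uniformization theorem of Mok.

The proof has two main ingredients, and it uses neither the K\"ahler--Ricci flow nor Berger's classification. The first is a gap theorem for the Lelong numbers of positively curved metrics on tangent bundles. The second is a flatness argument along rational curves, which turns the measurable metric into a holomorphic reductive $G$-structure.
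\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Semipositivity of the tangent bundle is among the most restrictive conditions in complex geometry. Mori \cite{Mor79} and Siu--Yau \cite{SY80} proved that a compact K\"ahler manifold of positive bisectional curvature is a projective space. After the splitting theorem of Howard--Smyth--Wu \cite{HSW81}, Mok \cite{Mok88} settled the semipositive case, known as the \textit{generalized Frankel conjecture}: the universal cover is the product of a complex Euclidean space and a Hermitian symmetric space of compact type.

Much recent work aims to carry this picture over to \textit{singular} Hermitian metrics. The Euclidean part is now well understood. Flatness criteria in the tradition of Demailly--Peternell--Schneider \cite{DPS94} hold for pseudo-effective sheaves, even on klt K\"ahler spaces by Cao--Deng--Matsumura \cite{CDM26}. Hosono--Iwai--Matsumura \cite{HIM22} and Matsumura--Qing \cite{MQ25} showed that a compact K\"ahler manifold with pseudo-effective tangent bundle has a finite \'etale cover which is a smooth family of rationally connected manifolds over a torus. These results are the singular counterpart of the splitting theorem. They leave the rationally connected fiber undetermined.

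Here we determine this fiber for singular \textit{K\"ahler} metrics, and so obtain the singular counterpart of Mok's theorem.

\begin{thm}\label{thm-main}
Let $X$ be a compact K\"ahler manifold, and let $h$ be a positively curved singular Hermitian metric on $T_X$. Assume that the fundamental form $\omega_h$ has locally integrable coefficients and is closed as a current. Then we have$:$
\begin{itemize}
\item[(i)] The universal cover of $X$ is biholomorphic to $\C^k\times M$, where $M$ is a Hermitian symmetric space of compact type.
\item[(ii)] The manifold $X$ carries a smooth, locally symmetric K\"ahler metric of semipositive bisectional curvature.
\item[(iii)] If $h$ is Ricci-flat outside a proper analytic subset, then $M$ is a product of projective spaces.
\end{itemize}
\end{thm}

The terminology is fixed in Subsection~\ref{subsec-metric}. The theorem applies in particular to K\"ahler metrics of semipositive bisectional curvature with cone singularities of angle at most $2\pi$ along an arbitrary divisor (Remark~\ref{rem-cone}). Assertion (iii) thus classifies the compact K\"ahler manifolds that support a flat metric of this kind, up to covering. Such polyhedral metrics exist on every projective space; see Panov \cite[Section~2]{Pan09}, where the case of real dimension four is also discussed. A different, distance-theoretic notion of lower bisectional curvature bound is studied by Lott \cite{Lot21}. Neither condition on $\omega_h$ can be removed (Remark~\ref{rem-sharp}).

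Let us recall why the known arguments do not apply. Mok deforms the metric by the K\"ahler--Ricci flow and shows, by a maximum principle, that the tangent directions of minimal rational curves are invariant under holonomy. He then concludes by Berger's theorem. The later proof of Gu \cite{Gu09} also uses the flow, and Ustinovskiy's study of smooth Hermitian metrics \cite{Ust20} uses a Hermitian version of it. In our setting the metric is only measurable. It has no parallel transport, and even its curvature need not be defined as a current \cite{Rau15}. Moreover, we do not know in advance that $T_X$ is nef or that the fiber is Fano.

Our first tool controls the failure of nefness. It needs no K\"ahler assumption.

\begin{thm}\label{thm-gap}
Let $X$ be a complex manifold, and let $h$ be a positively curved singular Hermitian metric on $T_X$. Let $Z\subset X$ be the analytic subset where the Lelong number of $\det h$ is at least $1$. If $f\colon C\to X$ is a holomorphic map from a compact Riemann surface with $f(C)\not\subset Z$, then $f^*T_X$ is nef.
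\end{thm}

This is special to tangent bundles. For a general bundle, a negative quotient on a curve forces only a positive Lelong number, whose size depends on the normal directions of the curve. For $T_X$, the same bundle governs both effects, and they balance exactly.

We now outline the proof of Theorem~\ref{thm-main} when $X$ is rationally connected. The integrability of $\omega_h$ shows that $Z$ has codimension at least two. By Theorem~\ref{thm-gap}, a family of rational curves of minimal degree is then smooth and proper over $X\setminus Z$. Hence the cone $\cC_x\subset T_xX$ of their tangent vectors at a general point is irreducible.

As in Mok's proof, the next goal is to show that these cones are parallel. We deduce this from flatness. A holomorphic section of $\Omega_X$ along a rational curve has constant norm, and is therefore parallel along the curve. These sections are exactly the conormal vectors of the cones. Since the Chern connection is torsion-free, parallelism along the curves implies parallelism of the cones in all directions (Proposition~\ref{prop-parallel}). This uses only one weak derivative of $h$.

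It follows that the orthogonal projection onto the equations of $\cC_x$ is a \textit{holomorphic} tensor on a Zariski open set, where it defines a reductive $G$-structure. The main difficulty is that this tensor could have poles along divisors where $h$ is singular. We exclude this by comparing the cones with their limits in $h$-unitary frames (Proposition~\ref{prop-divisor}). The $G$-structure then extends to $X$, and a theorem of Hwang--Mok \cite{HM97} completes the proof.

Finally, Section~\ref{sec-herm} discusses metrics that are not K\"ahler. Throughout the paper the metric is singular but the space is smooth. We do not treat singular spaces, nor do we settle the question, raised again in \cite{MZ26}, whether a rationally connected manifold with merely pseudo-effective tangent bundle has big anticanonical bundle.

\section{Tools and Preparations}\label{sec-pre}

In this section, $X$ is a connected complex manifold of dimension $n$ with a smooth Hermitian form $\omega_0$, which we take to be K\"ahler when $X$ is K\"ahler. Norms defined by $\omega_0$ are written $|\cdot|_0$. A \textit{Zariski open set} is the complement of a proper analytic subset. We refer to \cite{Dem} for psh functions and positive currents.

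\subsection{Singular K\"ahler metrics}\label{subsec-metric}

A singular Hermitian metric $h$ on $T_X$ is \textit{positively curved} if its dual $H:=h^*$ is a semipositive Hermitian form on each fiber of $\Omega_X$, definite almost everywhere, such that $\log|\eta|_H$ is psh for every nonzero local holomorphic $1$-form $\eta$. We use the following standard consequences \cite{Rau15,PT18}:
\begin{itemize}
\item the functions $|\cdot|_H$ and $|\cdot|_H^2$ are psh on the total space of $\Omega_X$;
\item $H$ is locally bounded, so $h$ is locally bounded below by a positive multiple of $\omega_0$;
\item in local coordinates, $\varphi:=\frac12\log\det H$ is psh.
\end{itemize}
The \textit{Ricci current} of $h$ is $\frac{\sqrt{-1}}{\pi}\partial\bar\partial\varphi\in c_1(X)$. The \textit{Lelong number of $\det h$} at $x$ is
$$
\nu(x):=\liminf_{y\to x}\frac{\varphi(y)}{\log|y-x|}.
$$
By Siu's theorem, $Z:=\{\nu\ge1\}$ is a proper analytic subset.

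\begin{defn}\label{def-skm}
A \textit{semipositive singular K\"ahler metric} on $X$ is a positively curved singular Hermitian metric $h$ on $T_X$ such that
$\omega_h:=\sqrt{-1}\sum h_{i\bar j}\,dz^i\wedge d\bar z^j$
has $L^1_{\loc}$ coefficients and satisfies $d\omega_h=0$ in the sense of currents.
\end{defn}

\begin{remark}\label{rem-cone}
Let $\omega$ be a smooth K\"ahler metric of semipositive bisectional curvature on $X\setminus D$, where $D$ is a divisor. Suppose that, near the general points of $D$, it has finite mass and dominates a positive multiple of $\omega_0$. This holds for cone singularities of angle at most $2\pi$. Then $\omega$ defines a semipositive singular K\"ahler metric on $X$. Indeed, the functions $\log|\eta|_H$ extend across the general points of $D$ because they are bounded above, and $\omega$ extends by zero to a closed current by the Skoda--El Mir theorem. Both psh functions and closed positive $(1,1)$-currents extend across analytic sets of codimension two, and the latter put no mass there.
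\end{remark}

\subsection{The Chern connection almost everywhere}\label{subsec-conn}

Let $h$ be a semipositive singular K\"ahler metric. Bounded psh functions lie in $W^{1,2}_{\loc}$. By polarization, the entries of $H$ lie in the algebra $L^\infty_{\loc}\cap W^{1,2}_{\loc}$. Hence the formula
$$
\partial\langle\eta,\sigma\rangle_H=\langle\nabla\eta,\sigma\rangle_H
\qquad(\eta,\sigma\text{ holomorphic})
$$
defines a $(1,0)$-connection $\nabla$ on $\Omega_X$ with measurable coefficients. We use the same symbol for the induced connections on tensor bundles.

We must also differentiate inverse matrices. Let $A$ be the Gram matrix of a holomorphic frame of a subbundle of $\Sym^d\Omega_X$. Locally, $\det A\ge c(\det H)^m$ with $m$ depending only on $n$ and $d$. By the coherence of multiplier ideals, $(\det H)^{-2m}$ is in $L^2_{\loc}$ on a Zariski open set. On that set, $u/\det A$ lies in $W^{1,1}_{\loc}$ and obeys the quotient rule for every $u\in L^\infty_{\loc}\cap W^{1,2}_{\loc}$. To see this, apply dominated convergence to $u/(\det A+\e)$ and its gradient.

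In particular, $h=H^{-1}$ is in $W^{1,1}_{\loc}$ on a Zariski open set, where $d\omega_h=0$ gives $\partial_ih_{j\bar k}=\partial_jh_{i\bar k}$ almost everywhere. Thus
\begin{equation}\label{eq-torsion}
\nabla\text{ is torsion-free almost everywhere.}
\end{equation}

A holomorphic subbundle $S$ of a tensor bundle, defined on a Zariski open set, is called \textit{parallel} if $\nabla S\subset\Omega_X\otimes S$ almost everywhere.

\begin{lemma}\label{lem-proj}
Let $S\subset\Sym^d\Omega_X$ be parallel. Then the orthogonal projection onto $S$ agrees almost everywhere with a holomorphic endomorphism $\pi$ on a Zariski open set. Moreover, $\nabla\pi=0$, and locally on $X$ we have
\begin{equation}\label{eq-bound}
|\pi|_0^2\le C(\tr_{\omega_0}\omega_h)^d\quad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
Take holomorphic frames $(s_a)$ of $S$ and $(e_j)$ of $\Sym^d\Omega_X$. Set $A:=(\langle s_a,s_b\rangle)$ and $B:=(\langle s_a,e_j\rangle)$. Writing $\nabla s=\Gamma s$, we get $\partial A=\Gamma A$ and $\partial B=\Gamma B$. Hence $\partial(A^{-1}B)=0$ almost everywhere. By the discussion above, this holds in the sense of distributions on a Zariski open set. The matrix of $\pi$ is the complex conjugate of $A^{-1}B$, so $\pi$ is holomorphic there.

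If $\sigma$ is a holomorphic section of $\ker\pi$, then $\langle\nabla\sigma,s_a\rangle=\partial\langle\sigma,s_a\rangle=0$. Thus $\ker\pi$ is also parallel, and $\nabla\pi=0$. Finally, $\pi$ has operator norm at most $1$ for $H$, and $(\tr_{\omega_0}\omega_h)^{-1}|\eta|_0^2\le|\eta|^2_H\le C|\eta|_0^2$ for covectors $\eta$. This gives \eqref{eq-bound}.
\end{proof}

\begin{lemma}\label{lem-split}
Let $S\subset\Omega_X$ be parallel. Then there is an $h$-orthogonal decomposition $T_X=T_1\oplus T_2$ into integrable holomorphic subbundles on all of $X$, where $T_1$ extends the annihilator of $S$. In local product coordinates, $h$ is a product of semipositive singular K\"ahler metrics.
\end{lemma}

\begin{proof}
For $d=1$, the estimate \eqref{eq-bound} says that $\pi$ is locally square integrable on $X$. So $\pi$ extends to a holomorphic idempotent on $X$, which gives the decomposition. Both summands are parallel, hence integrable by \eqref{eq-torsion}. In product coordinates, $\omega_h=\omega_1+\omega_2$ has no mixed terms. The equation $d\omega_h=0$ then says that each $\omega_i$ is closed and independent of the other group of variables. Each block of $H$ inherits the psh condition.
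\end{proof}

The next lemma is an elementary form of the principle that a flat quotient of a positively curved bundle splits off; compare \cite{HIM22}.

\begin{lemma}\label{lem-flat}
Let $F\colon Y\to X$ be a holomorphic submersion, and let $t$ be one of the coordinates of a chart of $Y$. Let $\eta$ be a holomorphic section of $F^*\Omega_X$ such that $|\eta|_H$ is independent of $t$. Then $\nabla_{\partial_t}\eta=0$ almost everywhere.
\end{lemma}

\begin{proof}
For a local holomorphic section $\sigma$ and $\lambda\in\C$, the function $|\eta+\lambda\sigma|_H^2$ is psh. Therefore
$$
\partial_t\partial_{\bar t}\bigl(2\operatorname{Re}(\bar\lambda\langle\eta,\sigma\rangle)+|\lambda|^2|\sigma|^2_H\bigr)\ge0
$$
as a distribution. Dividing by $|\lambda|$ and letting $\lambda\to0$ along all rays, we find $\partial_t\partial_{\bar t}\langle\eta,\sigma\rangle=0$. Applying this to $t\sigma$ as well gives $\partial_t\langle\eta,\sigma\rangle=0$. Since $F$ is a submersion, $H\circ F$ lies in $W^{1,2}_{\loc}$ and satisfies the chain rule. The claim follows.
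\end{proof}

\subsection{Minimal rational curves}\label{subsec-curves}

We follow \cite{Kol96,HM04}. Let $X$ be projective, and let $\cK$ be an irreducible component of the normalized space of rational curves on $X$. Let
$$
\cK\xleftarrow{\ \rho\ }\cU\xrightarrow{\ \mu\ }X
$$
be the universal $\PP^1$-bundle and the evaluation map. A member $f\colon\PP^1\to X$ is \textit{free} if $f^*T_X$ is nef. The map $\mu$ is smooth along free members. A member is \textit{standard} if
$$
f^*T_X\cong\cO(2)\oplus\cO(1)^{\oplus p}\oplus\cO^{\oplus q},\qquad p+q=n-1.
$$
Let $\cU^\circ\subset\cU$ be the Zariski open union of the standard members. On $\cU^\circ$, the positive summands form a subbundle $P\subset\mu^*T_X$ of rank $p+1$, which contains the relative tangent bundle $T_\rho$ as a line subbundle. The annihilator $P^\perp\subset\mu^*\Omega_X$ is trivial along each member, and it is generated there by $H^0(\PP^1,f^*\Omega_X)$.

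Deformation theory gives two further facts. First, the relative tangent bundle $T_\mu$ restricts to $\cO(-1)^{\oplus p}$ on each standard member. Second, for $x\in X$, the natural map
\begin{equation}\label{eq-tangent}
\bigl(T_\rho\setminus\{0\}\bigr)\big|_{\mu^{-1}(x)\cap\,\cU^\circ}\longrightarrow T_xX
\end{equation}
is an immersion whose tangent spaces are the fibers of $P$. The closure $\cC_x$ of its image is the cone over the \textit{variety of minimal rational tangents}. Its \textit{dual cone} $\cC_x^\vee\subset\Omega_{X,x}$, the closure of the union of its conormal spaces at smooth points, is the closure of the image of the natural map
\begin{equation}\label{eq-conormal}
\Psi_x\colon P^\perp\big|_{\mu^{-1}(x)\cap\,\cU^\circ}\longrightarrow\Omega_{X,x}.
\end{equation}

The second assertion below is Mok's parallel transport of the second fundamental form \cite{Mok08}. We include the short argument.

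\begin{lemma}\label{lem-rank}
Let $u\in\cU^\circ$, $x=\mu(u)$ and $\eta\in P^\perp_u$. The image of $d\Psi_x$ at $(u,\eta)$ annihilates $T_{\rho,u}$. Its dimension stays constant when $u$ moves along a member and $\eta$ follows a global section of $P^\perp$ on that member.
\end{lemma}

\begin{proof}
The image contains $P_u^\perp$. Modulo $P_u^\perp$, it is determined by the holomorphic pairing
$$
T_\mu\otimes P\to\cO,\qquad(\xi,s)\mapsto\eta(\xi s),
$$
where a local section $s$ of $P$ is differentiated along $\mu^{-1}(x)$ as a map to $T_xX$. This pairing vanishes for $s\in T_\rho$, because \eqref{eq-tangent} has tangent space $P$. This proves the first assertion. Along a member, we are left with a pairing $\cO(-1)^{\oplus p}\otimes\cO(1)^{\oplus p}\to\cO$, which has constant rank.
\end{proof}

\subsection{Structure theorems}\label{subsec-known}

We use the following four results.

\begin{thm}[{\cite[Theorem 1.1]{MQ25}; see \cite{HIM22} for the projective case}]\label{thm-mq}
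Let $X$ be a compact K\"ahler manifold such that $T_X$ has a positively curved singular Hermitian metric. Then a finite \'etale cover of $X$ admits a smooth fibration onto a complex torus whose very general fiber is rationally connected.
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{Hor07}}]\label{thm-hor}
Let $X$ be a rationally connected projective manifold. A decomposition of $T_X$ into two integrable subbundles is induced by a product decomposition of $X$.
\end{thm}

\begin{thm}[{\cite{CMS02}; see \cite[Proposition 10]{HM04}}]\label{thm-cms}
In the notation of Subsection~\ref{subsec-curves}, suppose that $\mu^{-1}(x)$ is projective and $\cC_x=T_xX$ for general $x$. Then $X\cong\PP^n$.
\end{thm}

\begin{thm}[{\cite[Main Theorem]{HM97}}]\label{thm-hm}
Let $G\subsetneq\GL(n,\C)$ be a connected reductive subgroup acting irreducibly on $\C^n$. If the frame bundle of a uniruled projective $n$-fold $X$ has a holomorphic reduction to $G$, then $X$ is an irreducible Hermitian symmetric space of compact type and of rank at least two.
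\end{thm}

\section{Technical results}\label{sec-tech}

We first prove the gap theorem, and then use it to construct a parallel family of irreducible cones.

\subsection{Proof of Theorem~\ref{thm-gap}}

Suppose that $E:=f^*T_X$ is not nef. Then $E^*$ has a stable subbundle $S$ of maximal slope $\lambda>0$. We will show that the covectors in $S$ have small $H$-norm near $f(C)$.

Fix $0<\e<\lambda$ and an area form on $C$. By the Narasimhan--Seshadri theorem, $S$ has a smooth metric of constant central curvature $\lambda$. The bundle $E$ is a successive extension of stable bundles of slope at least $-\lambda$. Rescaling the extensions, we obtain a smooth metric on $E$ with curvature at least $-(\lambda+\e)$. Norms without subscript refer to these two auxiliary metrics.

Expand these metrics in normal frames. By the compactness of $C$, for small $\delta>0$ every $t_0\in C$ is the center of a suitably normalized coordinate disc $\Delta$ of radius $\delta$ with the following property. Any $\zeta_0\in E_{t_0}$ and $\eta_0\in S_{t_0}$ extend to holomorphic sections $\zeta$ and $\eta$ near $\overline\Delta$ such that
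\begin{equation}\label{eq-discs}
|\zeta|\le e^{(\lambda+2\e)\delta^2}|\zeta_0|
\quad\text{and}\quad
|\eta|\le e^{-(\lambda-\e)\delta^2}|\eta_0|
\quad\text{on }\partial\Delta.
\end{equation}
Fix such a $\delta$, so small that each $f(\overline\Delta)$ lies well inside one of finitely many charts of $X$. Set
$$
a:=e^{(\lambda-\e)\delta^2},\qquad b:=e^{(\lambda+3\e)\delta^2},\qquad\text{so that }1<a<b.
$$

For small $\zeta\in E_t$ and for $\eta\in S_t$, let $\eta^\zeta$ be the covector at $\exp_{f(t)}\zeta$ obtained from $\eta$ by parallel transport. Here $\exp$ and the transport are defined by the Chern connection of $\omega_0$. Put
$$
m(r):=\sup\bigl\{\,|\eta^\zeta|_H\ :\ t\in C,\ |\zeta|\le r,\ |\eta|\le1\,\bigr\}.
$$
We claim that there is $r_0>0$ such that
\begin{equation}\label{eq-rec}
m(r)\le a^{-1}m(br)+C_1r\qquad\text{for }0<r\le r_0.
\end{equation}

Take $t_0$, $|\zeta_0|\le r$ and $|\eta_0|\le1$. In a chart containing $f(\overline\Delta)$, we have, with uniform error terms,
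$$
\exp_{f(t)}\zeta=f(t)+\zeta+O(|\zeta|^2),\qquad\eta^\zeta=\eta+O(|\zeta||\eta|).
$$
Consider the holomorphic disc $y(t):=f(t)+\zeta(t)+c$, where the constant $c=O(r^2)$ is chosen so that $y(t_0)=\exp_{f(t_0)}\zeta_0$. Use the chart to regard $\eta(t)$ as a covector at $y(t)$. Its $H$-norm is a subharmonic function of $t$. Since $H$ is bounded, its value at $t_0$ is $|\eta_0^{\zeta_0}|_H+O(r)$. On $\partial\Delta$ we have $y(t)=\exp_{f(t)}\zeta'$ with $\zeta'=\zeta(t)+O(r^2)$. By \eqref{eq-discs}, $|\zeta'|\le br$ for small $r$, and the boundary values are at most $a^{-1}m(br)+O(r)$. The maximum principle gives \eqref{eq-rec}.

Since $a<b$, iterating \eqref{eq-rec} yields $m(b^{-j}r_0)\le C_2a^{-j}$ for all $j\ge0$. As $m$ is increasing,
$$
m(r)\le C_3r^\theta,\qquad\theta:=\frac{\log a}{\log b}=\frac{\lambda-\e}{\lambda+3\e}.
$$
All eigenvalues of $H$ are bounded above, so $\det H\le C_4r^{2\theta}$ within distance $r$ of $f(C)$. Thus $\nu\ge\theta$ on $f(C)$. Letting $\e\to0$, we obtain $f(C)\subset Z$. \qed

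\subsection{Parallel cones of rational curves}

\begin{setup}\label{setup}
Let $X$ be a rationally connected projective manifold of dimension $n\ge2$, and let $h$ be a semipositive singular K\"ahler metric on $X$.

Given a prime divisor $D$, fix a rational function $z$ on $X$ with a simple zero along $D$. Near a general point $x_0\in D$, complete $z$ to coordinates $(z,w_1,\dots,w_{n-1})$. Take a polydisc $\Delta\times B$ centered at $x_0$ and relatively compact in this chart; it may be chosen arbitrarily small. For $K>0$, set
$$
\Sigma_K:=\Bigl\{(z,w)\in\Delta\times B\ :\ \det H>0,\ \sum_jh_{w_j\bar w_j}\le K\Bigr\}.
$$
\end{setup}

Closedness of $\omega_h$ prevents $h$ from blowing up along $D$ in the tangential directions, in the following weak sense.

\begin{lemma}\label{lem-slice}
There exists $K$ such that, for almost every $z\in\Delta$, the slice of $\Sigma_K$ over $z$ has at least half the measure of $B$. Consequently, no inequality $h_{z\bar z}\ge c|z|^{-2}$ with $c>0$ holds almost everywhere on $\Sigma_K$.
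\end{lemma}

\begin{proof}
Resolve $z$ to a morphism $z'\colon X'\to\PP^1$ by a modification $\tau\colon X'\to X$ which is an isomorphism over the chart. Pulling back local potentials defines a closed positive current $\tau^*\omega_h$. For every smooth semipositive $(1,1)$-form $\gamma$ with compact support in $\Delta$,
$$
\int_{\Delta\times B}\omega_h\wedge z^*\gamma\wedge\omega_0^{n-2}
\le\int_{X'}\tau^*\omega_h\wedge z'^*\gamma\wedge\tau^*\omega_0^{n-2}
=C\int_{\Delta}\gamma,
$$
where $C$ is an intersection number independent of $\gamma$. So the integral of $\sum_jh_{w_j\bar w_j}$ over $\{z\}\times B$ is an essentially bounded function of $z$. Chebyshev's inequality gives the first assertion. The second follows because $h_{z\bar z}$ is integrable and $|z|^{-2}$ is not.
\end{proof}

From now on we write $\Sigma$ for such a set $\Sigma_K$.

\begin{proposition}\label{prop-family}
In Setup~\ref{setup}, the set $Z$ has codimension at least two. Moreover, there is a family $\cK$ such that $\mu\colon\cU\to X$ is smooth, proper and surjective over $X\setminus Z$, with irreducible fibers. Each of these fibers meets $\cU^\circ$.
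\end{proposition}

\begin{proof}
Suppose that $Z$ contains a prime divisor $D$. Then $\varphi-\log|z|$ is psh by Siu's theorem, so $\det h\ge c|z|^{-2}$. On $\Sigma$, Hadamard's inequality gives $\det h\le K^{n-1}h_{z\bar z}$. This contradicts Lemma~\ref{lem-slice}.

Fix a polarization. Among the rational curves not contained in $Z$, take one of least degree, and let $\cK$ be a component containing it. By Theorem~\ref{thm-gap}, every member meeting $X\setminus Z$ is free. Thus $\mu$ is smooth over $X\setminus Z$. If a limit cycle of members passes through a point $x\notin Z$, then a component through $x$ is a rational curve not contained in $Z$. By minimality it is the whole cycle. Thus $\mu$ is proper over $X\setminus Z$.

The Stein factorization of $\mu$ gives a connected finite \'etale cover of $X\setminus Z$. This set is simply connected, since $X$ is simply connected and $Z$ has codimension at least two. So the fibers are smooth and connected, hence irreducible.

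Fix $x\notin Z$, and let $p+2$ be the anticanonical degree of the members. Then $\mu^{-1}(x)$ is a projective manifold of dimension $p$. By bend-and-break, only finitely many members join $x$ to another given point. Hence the members through $x$ sweep out a variety of dimension $p+1$. Let $f$ be a general one, with $f(0)=x$. By generic smoothness, the sections of $f^*T_X$ vanishing at $0$ span a space of dimension $p+1$ at a general point. So the nef bundle $f^*T_X$, of degree $p+2$, has exactly $p+1$ positive summands. This means that $f$ is standard.
\end{proof}

Fix this family. The cones $\cC_x$ are irreducible of dimension $p+1$. For each $d\ge1$, the forms of degree $d$ vanishing on $\cC_x$ are the fibers of a subbundle
$$
\cJ_d\subset\Sym^d\Omega_X
$$
on a Zariski open set.

\begin{proposition}\label{prop-parallel}
The subbundle $\cJ_d$ is parallel.
\end{proposition}

\begin{proof}
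Let $V$ be a small coordinate ball in $\Hom(\PP^1,X)$ consisting of parametrized standard members of $\cK$. The evaluation map $F\colon V\times\PP^1\to X$ is a submersion on each $V\times\{t\}$. Let $t$ be an affine coordinate on $\PP^1$, and put $v:=\partial_tF$. Let $\partial_s$ be any constant vector field on $V$. We first show that
\begin{equation}\label{eq-key}
\nabla_{\partial_s}v\in P\quad\text{almost everywhere.}
\end{equation}

The space of sections of $F^*\Omega_X$ on $\{s\}\times\PP^1$ has constant dimension $q$. Hence $P^\perp$ is generated by holomorphic sections $\eta$ of $F^*\Omega_X$ on $V\times\PP^1$. For such a section, the psh function $|\eta|_H$ and the holomorphic function $\eta(\partial_sF)$ are both constant along $\PP^1$. Lemma~\ref{lem-flat} gives $\nabla_{\partial_t}\eta=0$. By \eqref{eq-torsion},
$$
\eta(\nabla_{\partial_s}\partial_tF)=\eta(\nabla_{\partial_t}\partial_sF)
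=\partial_t\bigl(\eta(\partial_sF)\bigr)-(\nabla_{\partial_t}\eta)(\partial_sF)=0
$$
almost everywhere. This proves \eqref{eq-key}.

Now let $Q$ be a local holomorphic section of $\cJ_d$, regarded as a polynomial on each tangent space. Differentiating the identity $Q(v)=0$ gives
$$
0=(\nabla_{\partial_sF}Q)(v)+dQ|_v(\nabla_{\partial_s}v).
$$
The fiberwise differential $dQ|_v$ vanishes on $P$, which is tangent to the cone. So the last term vanishes by \eqref{eq-key}. The vectors $\partial_sF$ span $T_X$. By Fubini's theorem, for almost every $x$ in the image of $F$ and every $\xi\in T_xX$, the polynomial $\nabla_\xi Q$ therefore vanishes on a nonempty open subset of $\cC_x$. Since $\cC_x$ is irreducible, $\nabla_\xi Q\in\cJ_{d,x}$. Countably many such images cover $X\setminus Z$, and the proposition follows.
\end{proof}

\section{Proofs of the main results}\label{sec-proof}

\subsection{The indecomposable case}\label{subsec-indec}

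This subsection proves the following theorem.

\begin{thm}\label{thm-indec}
In Setup~\ref{setup}, assume that $\Omega_X$ has no parallel subbundle of rank strictly between $0$ and $n$. Then either $X\cong\PP^n$, or $X$ is an irreducible Hermitian symmetric space of compact type and of rank at least two. In the second case, the Ricci current of $h$ puts no mass on any divisor.
\end{thm}

If $q=0$, then $\cC_x=T_xX$ and Theorem~\ref{thm-cms} gives $X\cong\PP^n$. For the rest of this subsection, assume $q>0$.

Choose $d$ so large that $\cJ_d$ cuts out the cones $\cC_x$ on a Zariski open set. Let $\pi$ be the orthogonal projection onto $\cJ_d$. By Proposition~\ref{prop-parallel} and Lemma~\ref{lem-proj}, it is holomorphic and parallel on a possibly smaller Zariski open set $X^\circ\subset X\setminus Z$. A frame of $T_xX$ identifies $\pi_x$ with a point of the $\GL(n,\C)$-module
$$
W:=\End\bigl(\Sym^d(\C^n)^*\bigr).
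$$

\begin{lemma}\label{lem-orbit}
On $X^\circ$, the tensor $\pi$ takes its values in a single closed orbit $O\subset W$. The stabilizer $G$ of a point of $O$ is reductive and acts irreducibly on $\C^n$.
\end{lemma}

\begin{proof}
An invariant polynomial on $W$, evaluated on $\pi$, is a holomorphic function on $X^\circ$. Its differential vanishes almost everywhere because $\nabla\pi=0$, so it is constant.

For almost every $x$, the tensor $\pi_x$ is self-adjoint in an $h$-unitary frame. A self-adjoint matrix has the least Hilbert--Schmidt norm among its conjugates. Hence the orbit of $\pi_x$ is closed by the Kempf--Ness theorem \cite{KN79}. Invariant polynomials separate closed orbits. Thus almost all values of $\pi$, and by continuity all values, lie in one closed orbit $O$. The group $G$ is reductive by Matsushima's criterion.

The frames in which $\pi$ equals a fixed point of $O$ form a holomorphic principal $G$-bundle over $X^\circ$. In a holomorphic section of this bundle, $\nabla\pi=0$ says that the connection matrix takes values in the Lie algebra of $G$ almost everywhere. So every $G$-invariant subspace of $(\C^n)^*$ defines a parallel subbundle of $\Omega_X$. By hypothesis, $G$ acts irreducibly.
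\end{proof}

For $\Pi\in O$, let $\cC(\Pi)\subset\C^n$ be the common zero set of the forms in the image of $\Pi$. These cones are all linearly equivalent, and irreducible of dimension $p+1$. Their dual cones $\cC(\Pi)^\vee$ are irreducible of a common dimension $\ell\ge q>0$. The linear spans of $\cC(\Pi)$ and $\cC(\Pi)^\vee$ are invariant under the stabilizer of $\Pi$. By Lemma~\ref{lem-orbit},
\begin{equation}\label{eq-nondeg}
\text{neither $\cC(\Pi)$ nor $\cC(\Pi)^\vee$ is contained in a hyperplane.}
\end{equation}

\begin{proposition}\label{prop-divisor}
Let $D\subset X$ be any prime divisor. If $x_0\in D$ is general and the polydisc $\Delta\times B$ is small, then $h$ is essentially bounded on $\Sigma$.
\end{proposition}

\begin{proof}
Removing a null set, we may assume that $\Sigma\subset X^\circ$ and that $\pi$ is self-adjoint at each point of $\Sigma$.

We first describe limits of unitary frames. At $x\in\Sigma$, choose an $h$-unitary frame $e_1,\dots,e_n$ with
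$$
e_1,\dots,e_{n-1}\in\ker dz,\qquad dz(e_n)=|dz|_H.
$$
All these vectors are bounded for $\omega_0$, since $h$ is bounded below. On $\ker dz$ the metric $h$ is also bounded above, by the definition of $\Sigma$. In this frame, $\pi_x$ becomes an orthogonal projection belonging to $O$, and such projections form a compact set. Hence every sequence in $\Sigma$ has a subsequence $x_j\to x_\infty$ along which:
\begin{itemize}
\item[(a)] all the $e_i$ converge, and the limits of $e_1,\dots,e_{n-1}$ form a basis of $\ker dz$ at $x_\infty$;
\item[(b)] the matrices $\Pi_j$ of $\pi_{x_j}$ converge to some $\Pi_\infty\in O$.
\end{itemize}
We can write $\Pi_j=g_j\Pi_\infty$ with $g_j\to1$. So any limit of vectors of $\cC_{x_j}$, written in these frames, lies in $\cC(\Pi_\infty)$. The same holds for the dual cones.

By Proposition~\ref{prop-family}, the divisor $D':=\mu^{-1}(D\setminus Z)$ is irreducible and meets $\cU^\circ$. We distinguish two cases according to the position of $T_\rho$ at a general point of $D'$.

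\begin{case}
Suppose that $T_\rho$ is tangent to $D$ along $D'$. We show that this is impossible.

Take a point of $D'\cap\cU^\circ$ over $x_0$. Since $\mu$ is smooth, the maps \eqref{eq-tangent} give a holomorphic family of immersions
$$
y\longmapsto v(x,y)\in\cC_x,
$$
where $x$ is near $x_0$ and $y$ ranges over a small ball in $\C^{p+1}$. Choose the polydisc relatively compact in the domain of $x$. By assumption, $dz(v)$ vanishes when $z=0$, so $dz(v)=O(|z|)$.

By Lemma~\ref{lem-slice} and the inequality $h_{z\bar z}\,|dz|_H^2\ge1$, there is a sequence $x_j\in\Sigma$ along which $|z|/|dz|_H\to0$. Pass to a subsequence as above. The last coordinate of $v(x_j,y)$ in the unitary frame is $dz(v)/|dz|_H$, which tends to $0$. By (a), the other coordinates converge to the coordinates of $v(x_\infty,y)\in\ker dz$ in a basis of $\ker dz$.

In the limit we obtain an immersion of a $(p+1)$-dimensional ball into $\cC(\Pi_\infty)\cap(\C^{n-1}\times\{0\})$. As $\cC(\Pi_\infty)$ is irreducible of dimension $p+1$, it lies in this hyperplane. This contradicts \eqref{eq-nondeg}.
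\end{case}

\begin{case}
Suppose that $T_\rho$ is transverse to $D$ at a general point of $D'$. Then $D'$ dominates $\cK$.

At a general point of the total space of $P^\perp$, the map $\Psi_x$ of \eqref{eq-conormal} has rank $\ell$. By Lemma~\ref{lem-rank}, the same is true at a general point of $P^\perp|_{D'}$. Near such a point over $x_0$, we obtain a holomorphic family of maps of rank $\ell$
$$
y\longmapsto\eta(x,y)\in\cC_x^\vee,
$$
where $x$ is near $x_0$ and $y$ ranges over a small ball in $\C^{n-1}$. Again choose the polydisc relatively compact in the domain of $x$. We may assume that $dz$ is nonzero on the corresponding lines $T_\rho$. By the first assertion of Lemma~\ref{lem-rank}, $dz$ is then never in the image of $d_y\eta$. So these maps still have rank $\ell$ modulo $\C\,dz$.

Suppose that $|dz|_H\to0$ along a sequence $x_j\in\Sigma$, and pass to a subsequence as above. The limit of $e_n$ lies in $\ker dz$. Hence the coordinate maps $\eta\mapsto(\eta(e_1),\dots,\eta(e_n))$ converge to a linear map
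$$
R\colon\Omega_{X,x_\infty}\to(\C^n)^*
$$
with kernel $\C\,dz$. The map $y\mapsto R(\eta(x_\infty,y))$ has rank $\ell$ and takes values in $\cC(\Pi_\infty)^\vee$. Its image is therefore Zariski dense in this irreducible cone. But the image of $R$ is a hyperplane, contrary to \eqref{eq-nondeg}.

Thus $|dz|_H$ is bounded below by a positive constant on $\Sigma$. The unitary frames then stay in a compact set of frames, which means that $h$ is bounded on $\Sigma$. \qedhere
\end{case}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-indec}]
We show that $\pi$ extends holomorphically to $X$. By Hartogs' theorem, it suffices to work near a general point of a divisorial component $D$ of $X\setminus X^\circ$.

Use the Euclidean norm of the chart. The function $|\pi|^{2/d}$ is psh outside $D$, and it is integrable by \eqref{eq-bound}. The mean value inequality gives $|\pi|\le C|z|^{-N}$ for some $N$, so $\pi$ is meromorphic along $D$. By Proposition~\ref{prop-divisor} and \eqref{eq-bound}, there is a constant $K'$ with $|\pi|\le K'$ almost everywhere on $\Sigma$. If $\pi$ had a pole along $D$, the measure of
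$$
\{w\in B:|\pi(z,w)|\le K'\}
$$
would tend to $0$ as $z\to0$. This contradicts Lemma~\ref{lem-slice}.

The extension takes values in $O$, because $O$ is closed. It therefore defines a holomorphic $G$-structure on $X$. As $X$ is simply connected, this structure reduces to the identity component $G^0$. The argument of Lemma~\ref{lem-orbit} shows that $G^0$ also acts irreducibly. It is a proper subgroup of $\GL(n,\C)$, since it preserves a cone of dimension $p+1<n$. Theorem~\ref{thm-hm} now identifies $X$.

Finally, if the Ricci current had mass on a prime divisor $D$, then $\det h\ge c|z|^{-2\alpha}$ near a general point of $D$ for some $\alpha>0$. This is excluded by Proposition~\ref{prop-divisor} and Lemma~\ref{lem-slice}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We proceed in three steps.

\begin{step}
We split off the Euclidean factor. By Theorem~\ref{thm-mq}, a finite \'etale cover $X'$ of $X$ has a smooth fibration $g\colon X'\to A$ onto a torus of some dimension $k$, with a rationally connected fiber $M$. This fiber is projective and simply connected.

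Every holomorphic $1$-form on $X'$ has constant norm, so it is parallel by Lemma~\ref{lem-flat}. Hence $g^*\Omega_A$ is parallel. By Lemma~\ref{lem-split}, $T_{X'/A}$ has an integrable holomorphic complement which is orthogonal to it. Ehresmann's theorem identifies the universal cover with $\C^k\times M$, compatibly with this splitting. By Lemma~\ref{lem-split} again, the pullback of $h$ is the product of a constant metric on $\C^k$ and a semipositive singular K\"ahler metric $h_M$ on $M$.
\end{step}

\begin{step}
We prove (i) and (iii). By Lemma~\ref{lem-split}, Theorem~\ref{thm-hor} and induction on the dimension, we can write
$$
(M,h_M)=\prod_i(M_i,h_i),
$$
where each $M_i$ is rationally connected and $h_i$ is a semipositive singular K\"ahler metric for which $\Omega_{M_i}$ has no nontrivial parallel subbundle. A factor of dimension one is $\PP^1$. Theorem~\ref{thm-indec} applies to all other factors, and (i) follows.

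Under the hypothesis of (iii), the Ricci current of each $h_i$ is supported on a proper analytic subset. By the support theorem, it is an effective $\mathbb R$-divisor. This divisor is nonzero because $M_i$ is Fano. By the last assertion of Theorem~\ref{thm-indec}, $M_i$ is a projective space.
\end{step}

\begin{step}
We prove (ii). The deck transformations of $\C^k\times M\to X$ preserve the metric and permute the maximal compact connected subvarieties $\{\mathrm{pt}\}\times M$. So they also preserve the orthogonal foliation, and they act factor by factor. They act on $\C^k$ by Euclidean motions. On $M$ they preserve the measure $\omega_{h_M}^{\dim M}$, defined pointwise almost everywhere. This measure is absolutely continuous and nonzero. It is finite, because on a compact K\"ahler manifold the absolutely continuous part of a closed positive $(1,1)$-current has integrable top power \cite[Section~2]{Bou02}.

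The following standard argument of Furstenberg shows that the stabilizer of this measure is relatively compact in $\Aut(M)$. Embed $M$ in $\PP^N$ by a complete plurianticanonical system, so that $\Aut(M)$ is closed in $\mathrm{PGL}(N+1,\C)$. A divergent sequence in $\Aut(M)$ has a subsequence whose normalized matrices converge to a nonzero singular matrix. These maps send almost every point of $M$ towards a proper linear subspace. An invariant finite absolutely continuous measure would then be concentrated on a hyperplane section of $M$, which is absurd.

The holomorphic isometry group of the symmetric K\"ahler--Einstein metric is a maximal compact subgroup of $\Aut(M)$, and all maximal compact subgroups are conjugate. Hence the deck group preserves a symmetric K\"ahler metric on $M$. Its product with the constant metric on $\C^k$ descends to the required metric on $X$. \qedhere
\end{step}
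\end{proof}

\section{Positively curved metrics which are not K\"ahler}\label{sec-herm}

Theorem~\ref{thm-gap} also has a consequence for Hermitian metrics. It relies on the recent preprint of Jiang--Li \cite{JL26}, whose main theorem states that a rationally connected projective manifold on which every rational curve is free is rational homogeneous. That result is not used elsewhere in this paper.

\begin{cor}\label{cor-herm}
Let $X$ be a rationally connected projective manifold, and let $h$ be a positively curved singular Hermitian metric on $T_X$. If all Lelong numbers of $\det h$ are less than $1$, then $T_X$ is nef. Hence, by \cite{JL26}, $X$ is rational homogeneous.
\end{cor}

\begin{proof}
Here $Z$ is empty, so $T_X$ is nef on every curve by Theorem~\ref{thm-gap}.
\end{proof}

\begin{remark}\label{rem-sharp}
Holomorphic vector fields $\xi_1,\dots,\xi_N$ which span $T_X$ at a general point define a positively curved metric by $|\eta|_H^2:=\sum_a|\eta(\xi_a)|^2$. Such metrics show that our hypotheses are needed.

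(1) On the blow-up of $\PP^2$ at a point, the vector fields generate $T_X(-\log E)$, where $E$ is the exceptional curve. So $\nu=1$ on $E$ and $\nu=0$ elsewhere, while $T_X|_E$ is not nef. The constant $1$ in Theorem~\ref{thm-gap} and Corollary~\ref{cor-herm} is therefore optimal.

(2) On a rational homogeneous space which is not symmetric, the metric is smooth. Thus closedness cannot be dropped from Theorem~\ref{thm-main}.

(3) On any smooth projective toric variety, the invariant vector fields give a metric which is flat and K\"ahler on the open torus. Thus the integrability of $\omega_h$ cannot be dropped either.
\end{remark}

The metrics in (1) and (3) have infinite volume. This suggests a common strengthening of the homogeneity statements in Theorem~\ref{thm-main} and Corollary~\ref{cor-herm}, which our argument does not give.

\begin{question}
Let $X$ be a rationally connected projective manifold with a positively curved singular Hermitian metric $h$ on $T_X$ such that $\det h$ is integrable. Is $X$ rational homogeneous?
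\end{question}

\end{document}
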